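\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{nntheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\evol}{evol}
\DeclareMathOperator{\id}{id}

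\begin{document}

\title{Integrating tame Lie algebras via smoothing operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Lie's Third Theorem for tame Fr\'echet Lie algebras, with no assumption on the exponential function. Such a Lie algebra comes from a tame local Lie group if and only if the linear equation $u'+[\xi,u]=0$ is solvable with tame estimates. The exponential function, which is in general not a chart, is replaced by an infinite product of exponentials ordered by frequency.

As an application, we extend two theorems of finite-dimensional Lie theory to transitive groups of diffeomorphisms of a compact manifold. A closed transitive Lie algebra of vector fields integrates to a regular Lie group of diffeomorphisms if and only if it is invariant under its own flows. A closed group of diffeomorphisms with transitive Lie algebra is a regular Lie group in the induced topology.
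\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The integration of a Lie algebra has two steps: one constructs a local Lie group, and then one tries to enlarge it to a global object. In infinite dimensions both steps can fail. The obstruction to the second step was found by van Est and Korthagen \cite{EK64} and is described by periods \cite{Nee02}. Wockel and Zhu \cite{WZ16} showed how to get around it: a locally exponential Lie algebra with complemented, Mackey-complete center always integrates to an \'etale Lie $2$-group.

In this theory the first step is a hypothesis. A locally exponential Lie algebra has a local group by definition, and this local group has exponential coordinates. Already the Lie algebra $\cV(M)$ of vector fields on a compact manifold is not of this kind. The recent monograph of Gl\"ockner and Neeb describes the search for integrability criteria outside the locally exponential class as a much harder problem \cite[Introduction]{GN26}; see also \cite{Mil84} and \cite[Sections VI and VII]{Nee06}.

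The difficulty is to find a chart. Spaces of paths yield diffeological groups in considerable generality \cite{Les03}, but they do not yield manifolds. For groups of diffeomorphisms, charts have mostly come from the geometry at hand, as for the volume-preserving, symplectic and contact groups \cite{EM70,Omo97,Ham82}. The general results on subalgebras assume finite dimension \cite{Pal57}, estimates for a splitting as in a Frobenius theorem \cite{Omo97,Les92}, or the existence of canonical coordinates \cite{Rob97}.

In this paper we settle the first step for \emph{tame} Lie algebras. This class contains all Lie algebras in the Nash--Moser category of Hamilton \cite{Ham82}, in particular all Banach--Lie algebras and $\cV(M)$. It also contains non-integrable Lie algebras such as the complexification of $\cV(S^1)$ \cite{Lem97}, so some condition is needed. In a regular Lie group the adjoint action solves the \emph{adjoint equation}
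\[
 u'(t)+[\xi(t),u(t)]=0,\qquad u(0)=v .
\]
We call a tame Lie algebra \emph{well-posed} if this linear equation is solvable with a tame estimate for all small curves $\xi$ (Definition \ref{def:wp}). We show that there is no further obstruction.

\medskip

Here is the idea. A tame space has smoothing operators, so each element splits as $x=\sum_j\Delta_jx$, where $\Delta_jx$ should be thought of as the part of frequency $2^j$. In place of $\exp(x)$ we consider
\begin{equation}\label{eq:product}
 \exp(\Delta_0x)\,\exp(\Delta_1x)\,\exp(\Delta_2x)\cdots .
\end{equation}
In the left logarithmic derivative of \eqref{eq:product} in the direction $v$, the piece $\Delta_jv$ is conjugated only by the factors of index at least $j$. This conjugation loses derivatives, which costs a power of $2^j$. But these factors tend to the identity faster than every power of $2^{-j}$. Hence the logarithmic derivative differs from the identity by a small smoothing operator, and so it is invertible. Moreover, it can be written down using only the adjoint equation, before any group exists.

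The estimate is in the spirit of Bony's paraproducts \cite{Bon81}, and \eqref{eq:product} is a relative of canonical coordinates of the second kind (cf.\ \cite{Rob97}). Recovering a local group from its Maurer--Cartan form is the classical strategy of F.~Schur, and our use of paths follows \cite[Section 1.14]{DK00}.

\medskip

Section \ref{sec:tame} sets up tame Lie algebras and their adjoint equation. Section \ref{sec:mc} constructs the Maurer--Cartan form of \eqref{eq:product} and proves the estimate on which everything else rests.

Section \ref{sec:lie3} turns this form into a local group. The main result is the following (Theorem \ref{thm:lie3} and Proposition \ref{prop:lie2}).

\begin{nntheorem}
A tame Lie algebra is the Lie algebra of a tame local Lie group if and only if it is well-posed. Differentiation is an equivalence from the category of tame local Lie groups to the category of well-posed tame Lie algebras.
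\end{nntheorem}

On a Hilbert scale, well-posedness follows from an inequality for the bracket (Corollary \ref{cor:energy}). We also obtain an integral subgroup theorem for tame Lie groups (Theorem \ref{thm:sub}). Together with \cite{WZ16} this gives \'etale Lie $2$-groups for Lie algebras that need not be locally exponential (Corollary \ref{cor:global}).

Section \ref{sec:diff} treats diffeomorphism groups. A subalgebra of $\cV(M)$ is \emph{transitive} if its elements span every tangent space. The Lie algebra of a closed subgroup of $\Diff(M)$ consists of the vector fields whose flows lie in it. The next statement (Theorems \ref{thm:palais} and \ref{thm:cartan}) has no tameness assumption.

\begin{nntheorem}
Let $M$ be a compact manifold.
\begin{itemize}
\item[a)] A closed transitive subalgebra of $\cV(M)$ is the Lie algebra of a regular integral subgroup of $\Diff(M)$ if and only if it is invariant under the flows of its elements.
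\item[b)] A closed subgroup of $\Diff(M)$ with transitive Lie algebra is a submanifold of $\Diff(M)$ and a regular tame Lie group.
\end{itemize}
\end{nntheorem}

Part a) is an infinite-dimensional Lie--Palais theorem, and part b) is a version of Cartan's closed subgroup theorem. For instance, the automorphism group of any family of tensor fields and distributions on $M$ is a Lie group as soon as the infinitesimal automorphisms are transitive. No ellipticity, analyticity or local normal form of the structure is required. To our knowledge both theorems are new.

An appendix proves the form of the Nash--Moser theorem that we use.

\section*{Conventions}

Smooth maps, Lie groups and regularity are understood as in \cite{Mil84,Nee06}. We put $I=[0,1]$, and $M$ is a compact manifold without boundary.

A \emph{graded} space is a real Fr\'echet space $E$ with a defining sequence of seminorms $\|\cdot\|_0\le\|\cdot\|_1\le\cdots$. Closed subspaces and quotients carry the induced gradings. The spaces $C(I,E)$ and $C^1(I,E)$ are graded by $\sup_t\|c(t)\|_n$ and $\sup_t(\|c(t)\|_n+\|c'(t)\|_n)$, and $\cV(M)$ is graded by the $C^n$-norms.

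We write $a\lesssim b$ if $a\le Cb$, where $C$ depends only on the fixed data and on the indices of the seminorms involved. For a sequence in $E$, the notation $a_k=O(\eps_k)$ means that $a_k/\eps_k$ is bounded in every seminorm.

\section{Tame Lie algebras and their adjoint equation}\label{sec:tame}

\subsection{Tame calculus}

Following \cite[II.2]{Ham82}, a continuous map $f$ from an open subset of a graded space to a graded space is \emph{tame} if near each point there is an $r$ such that $\|f(x)\|_n\lesssim1+\|x\|_{n+r}$ for all $n$. It is \emph{smooth tame} if it is smooth and all $d^kf$, $k\ge0$, are tame. Smooth tame maps are closed under composition, and they induce smooth tame maps on spaces of continuous or $C^1$ curves.

If $(x,v)\mapsto L(x)v$ is tame and linear in $v$, then rescaling $v$ gives $r$ and $\delta>0$ with
\begin{equation}\label{eq:lin}
 \|L(x)v\|_n\lesssim\|v\|_{n+r}+\|x\|_{n+r}\|v\|_r\qquad\text{for }\|x\|_r<\delta .
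\end{equation}
Multilinear maps are treated in the same way.

\begin{definition}
A graded space $E$ is \emph{tame} if there are an $r\ge0$ and linear maps $S_\theta\colon E\to E$ for $\theta\ge1$, called \emph{smoothing operators}, such that for all $m\le n$
\begin{equation}\label{eq:smoothing}
 \|S_\theta x\|_n\lesssim\theta^{n-m+r}\|x\|_m,\qquad
 \|x-S_\theta x\|_m\lesssim\theta^{m-n+r}\|x\|_n .
\end{equation}
\end{definition}

The tame spaces of \cite[II.1.3]{Ham82} are tame direct summands of spaces of exponentially decreasing sequences. Truncation of sequences shows that they are tame in our sense, after finitely many seminorms have been discarded. If $E$ is tame, then so are $C(I,E)$ and $C^1(I,E)$, with $S_\theta$ acting pointwise.

On a tame space $\|\cdot\|_0$ is a norm, because $S_\theta x\to x$. Put $m'=4(m+r)$. Splitting $x=S_\theta x+(x-S_\theta x)$ with $\theta^{m'}=\|x\|_{m'}/\|x\|_0$ gives the interpolation inequalities
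\begin{equation}\label{eq:interp}
 \|x\|_m\lesssim\|x\|_0^{3/4}\|x\|_{m'}^{1/4},\qquad\text{and hence}\qquad
 \|x\|_m^2\lesssim\|x\|_0\|x\|_{m'} .
\end{equation}

\begin{lemma}[cf.\ {\cite[II.3.1]{Ham82}}]\label{lem:inverse}
Let $L(x)$, $\|x\|_r<\delta$, be a smooth tame family of linear bijections whose inverses $V(x)$ satisfy an estimate \eqref{eq:lin}. Then $V$ is smooth tame.
\end{lemma}

\begin{proof}
The estimate and the identity $V(y)-V(x)=-V(y)(L(y)-L(x))V(x)$ show that $V$ is continuous, and then that $dV=-V\,dL\,V$. The claim follows by induction.
\end{proof}

\begin{lemma}\label{lem:inj}
Let $f$ be a smooth map from a zero neighborhood in a tame space to a Fr\'echet space. Suppose that $\|v\|_0\le q(df(x)v)$ for some continuous seminorm $q$, all $v$, and all $x$ near $0$. Then $f$ is injective near $0$.
\end{lemma}

\begin{proof}
By continuity of $d^2f$ there is an $m$ with $q(d^2f(x)(v,v))\lesssim\|v\|_m^2$ for $x$ in a convex zero neighborhood. If $f(x+v)=f(x)$ for two points of this neighborhood, then Taylor's formula and \eqref{eq:interp} give $\|v\|_0\lesssim\|v\|_0\|v\|_{m'}$. So $v=0$ if $\|v\|_{m'}$ is small.
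\end{proof}

\begin{definition}
A \emph{tame Lie algebra} is a tame space with a tame Lie bracket. A \emph{tame local Lie group} is a tame space with germs at $0$ of smooth tame maps $(x,y)\mapsto x*y$ and $x\mapsto x^{-1}$ that satisfy the group axioms near the unit $0$. The morphisms are tame homomorphisms and germs of smooth tame homomorphisms, respectively. A \emph{tame Lie group} is a Lie group with a chart at the identity in which its germ is a tame local Lie group.
\end{definition}

Banach--Lie groups are tame, with $S_\theta=\id$. The group $\Diff(M)$ is tame by \cite[II.2.3]{Ham82}.

\subsection{The adjoint equation}

\begin{definition}\label{def:wp}
A tame Lie algebra $\fg$ is \emph{well-posed} if there are $r$ and $\delta>0$ with the following property. For all $v\in\fg$ and all $\xi\in C(I,\fg)$ with $\|\xi\|_r<\delta$, the equation
\[
 u'+[\xi,u]=0,\qquad u(0)=v
\]
has a solution $u\in C^1(I,\fg)$, and every solution satisfies
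\begin{equation}\label{eq:wp}
 \|u(t)\|_n\lesssim\|v\|_{n+r}+\|\xi\|_{n+r}\|v\|_r\qquad(n\ge0,\ t\in I).
\end{equation}
\end{definition}

Let $\fg$ be well-posed. We fix one $r$ for which \eqref{eq:smoothing}, \eqref{eq:wp} and
\begin{equation}\label{eq:bracket}
 \|[x,y]\|_n\lesssim\|x\|_{n+r}\|y\|_r+\|x\|_r\|y\|_{n+r}
\end{equation}
all hold. Solutions are unique by \eqref{eq:wp}. Reparametrizing a subinterval of $I$ affinely, in either direction, does not increase the seminorms of $\xi$. So there are linear operators $A_\xi(t,s)$, $s,t\in I$, that send the value at $s$ of a solution to its value at $t$. They satisfy $A_\xi(t,s)A_\xi(s,s')=A_\xi(t,s')$, and $A_\xi(t,s)v$ obeys the bound \eqref{eq:wp}.

\begin{lemma}\label{lem:duhamel}
For $\|\xi\|_r<\delta$ the map
\[
 L(\xi)\colon C^1(I,\fg)\to\fg\times C(I,\fg),\qquad u\mapsto(u(0),\,u'+[\xi,u])
\]
is bijective. The family of inverses is smooth tame and is given by
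\begin{equation}\label{eq:duhamel}
 \big(L(\xi)^{-1}(v,\zeta)\big)(t)=A_\xi(t,0)v+\int_0^tA_\xi(t,s)\zeta(s)\,ds .
\end{equation}
\end{lemma}

\begin{proof}
For fixed $\xi$ the operators $A_\xi(t,s)$ are equicontinuous. Since $t\mapsto A_\xi(t,0)w$ is $C^1$ for each $w$, it follows that $s\mapsto A_\xi(s,0)^{-1}\zeta(s)$ is continuous. It also follows that the product rule applies to $A_\xi(t,0)\big(v+\int_0^tA_\xi(s,0)^{-1}\zeta(s)\,ds\big)$. Thus \eqref{eq:duhamel} is a right inverse of the injective map $L(\xi)$. It satisfies an estimate \eqref{eq:lin} by \eqref{eq:wp} and \eqref{eq:bracket}, so Lemma \ref{lem:inverse} applies.
\end{proof}

\section{The Maurer--Cartan form construction}\label{sec:mc}

\begin{definition}
A \emph{Maurer--Cartan coframe} for a tame Lie algebra $\fg$ is a smooth tame family of linear bijections $\kappa_x\colon\fg\to\fg$, defined for $x$ near $0\in\fg$ and with smooth tame family of inverses, such that $\kappa_0=\id$ and
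\begin{equation}\label{eq:mc}
 (d_v\kappa)w-(d_w\kappa)v+[\kappa v,\kappa w]=0 .
\end{equation}
Here $d_v$ is the derivative with respect to $x$ in the direction $v$.
\end{definition}

Let $\fg$ be well-posed. Put $\Delta_0=S_1$ and $\Delta_j=S_{2^j}-S_{2^{j-1}}$ for $j\ge1$. Then $x=\sum_j\Delta_jx$, and \eqref{eq:smoothing} gives, for all $n,l\ge0$,
\begin{equation}\label{eq:delta}
 \|\Delta_jx\|_n\lesssim2^{j(n+r)}\|x\|_0,\qquad
 \|\Delta_jx\|_n\lesssim2^{-jl}\|x\|_{n+l+r}.
\end{equation}
Let $t_j=1-2^{-j}$. Choose continuous functions $\chi_j\ge0$, supported in $(t_j,t_{j+1})$, with $\int\chi_j=1$ and $\chi_j\le2^{j+1}$. We turn an element $x$ into a curve that runs through its pieces in the order of increasing frequency:
\[
 (\Lambda x)(t):=\sum_{j\ge0}\chi_j(t)\,\Delta_jx .
\]
By \eqref{eq:delta},
\begin{equation}\label{eq:tail}
 \|(\Lambda x)(t)\|_n\lesssim2^{-jl}\|x\|_{n+l+r+1}\qquad\text{for }t\ge t_j .
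\end{equation}
So $\Lambda x$ is continuous also at $t=1$, the linear map $\Lambda\colon\fg\to C(I,\fg)$ is tame, and $\int_0^1\Lambda x=x$. For small $\|x\|_{2r+1}$ we have $\|\Lambda x\|_r<\delta$, and we define
\begin{equation}\label{eq:kappa}
 \kappa_xv:=\int_0^1A_{\Lambda x}(1,t)\,(\Lambda v)(t)\,dt .
\end{equation}

\begin{lemma}\label{lem:mc}
The family $\kappa$ is smooth tame and satisfies \eqref{eq:mc}.
\end{lemma}

\begin{proof}
We have $\kappa_xv=\eta_v(1)$ for $\eta_v:=L(\Lambda x)^{-1}(0,\Lambda v)$, which is a smooth tame function of $(x,v)$ by Lemma \ref{lem:duhamel}. Write $\nabla u=u'+[\Lambda x,u]$. Differentiating $\nabla\eta_w=\Lambda w$ with respect to $x$ gives the first of the following identities, and the Jacobi identity gives the second:
\[
 \nabla(d_v\eta_w)=-[\Lambda v,\eta_w],\qquad
 \nabla[\eta_v,\eta_w]=[\Lambda v,\eta_w]+[\eta_v,\Lambda w].
\]
Hence $R=d_v\eta_w-d_w\eta_v+[\eta_v,\eta_w]$ satisfies $\nabla R=0$ and $R(0)=0$. By uniqueness $R(1)=0$, which is \eqref{eq:mc}.
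\end{proof}

So far the order of the pieces has played no role. It enters in the next lemma, whose right-hand side contains only the lowest norm of $v$.

\begin{lemma}\label{lem:key}
Let $K_x=\kappa_x-\id$ and $s=5r+1$. If $\|x\|_s$ is small enough, then
\begin{equation}\label{eq:key}
 \|K_xv\|_n\lesssim\|x\|_{n+s}\,\|v\|_0\qquad\text{for all }n\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
Put $\xi=\Lambda x$, and assume $\|x\|_s\le1$ and $\|\xi\|_r<\delta$. The adjoint equation gives
\begin{equation}\label{eq:K}
 K_xv=-\sum_{j\ge0}\int_{t_j}^{t_{j+1}}\chi_j(t)\int_t^1\big[\xi(\tau),A_\xi(\tau,t)\Delta_jv\big]\,d\tau\,dt .
\end{equation}
Fix $t_j\le t\le\tau$ and let $u=A_\xi(\tau,t)\Delta_jv$. By \eqref{eq:wp}, the first inequality in \eqref{eq:delta}, and \eqref{eq:tail} with $l=0$,
\[
 \|u\|_r\lesssim2^{3jr}\|v\|_0,\qquad
 \|u\|_{n+r}\lesssim\big(2^{j(n+3r)}+2^{2jr}\|x\|_{n+3r+1}\big)\|v\|_0 .
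\]
With \eqref{eq:bracket} we get
\[
 \|[\xi(\tau),u]\|_n\lesssim\Big(2^{3jr}\|\xi(\tau)\|_{n+r}+2^{j(n+3r)}\|\xi(\tau)\|_r
 +2^{2jr}\|\xi(\tau)\|_r\|x\|_{n+3r+1}\Big)\|v\|_0 .
\]
Since $\tau\ge t_j$, we may apply \eqref{eq:tail} to the three terms with $l=3r$, $l=n+3r$ and $l=2r$, respectively. The first two are then $\lesssim\|x\|_{n+s}$. The third is $\lesssim\|x\|_{4r+1}\|x\|_{n+3r+1}\le\|x\|_{n+s}$. The inner integral in \eqref{eq:K} runs over an interval of length at most $2^{-j}$, so summation over $j$ proves the claim.
\end{proof}

\begin{proposition}\label{prop:coframe}
If $\fg$ is well-posed, then \eqref{eq:kappa} is a Maurer--Cartan coframe for $\fg$.
\end{proposition}

\begin{proof}
Clearly $\kappa_0=\id$. By \eqref{eq:key} we have $\|K_xv\|_0\le\frac12\|v\|_0$ if $\|x\|_s$ is small. Applying \eqref{eq:key} once more gives $\|K_x^kv\|_n\lesssim2^{-k}\|x\|_{n+s}\|v\|_0$ for $k\ge1$. Hence $\sum_k(-K_x)^kv$ converges in $\fg$, the map $\kappa_x$ is bijective, and
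\[
 \|\kappa_x^{-1}v\|_0\le2\|v\|_0,\qquad
 \|\kappa_x^{-1}v\|_n\lesssim\|v\|_n+\|x\|_{n+s}\|v\|_0 .
\]
Now use Lemmas \ref{lem:inverse} and \ref{lem:mc}.
\end{proof}

\section{Lie's Third Theorem}\label{sec:lie3}

\subsection{Developing curves}

Let $\kappa$ be a Maurer--Cartan coframe for a tame Lie algebra $\fg$. The \emph{logarithmic derivative} of a $C^1$ curve $c$ near $0$ is $\delta c:=\kappa_cc'$. Equation \eqref{eq:mc} shows that its derivative in the direction $w\in C^1(I,\fg)$ is
\begin{equation}\label{eq:variation}
 d_w(\delta c)=\eta'+[\delta c,\eta],\qquad\text{where }\eta=\kappa_cw .
\end{equation}
The left Maurer--Cartan form of a tame local Lie group is a Maurer--Cartan coframe for its Lie algebra. In that case $\Ad$ is smooth tame, and the usual formula for its derivative reads
\begin{equation}\label{eq:Ad}
 (\Ad(c)\eta)'=\Ad(c)\big(\eta'+[\delta c,\eta]\big).
\end{equation}

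\begin{lemma}\label{lem:develop}
Suppose that $\fg$ is well-posed, or that $\kappa$ is the Maurer--Cartan form of a tame local Lie group. Then
\[
 \Psi(c):=(c(0),\delta c)
\]
is a diffeomorphism between open zero neighborhoods in $C^1(I,\fg)$ and $\fg\times C(I,\fg)$, and $\Psi^{-1}$ is smooth tame.
\end{lemma}

\begin{proof}
The map $\Psi$ is smooth tame. By \eqref{eq:variation}, the equation $d\Psi(c)w=(v,\zeta)$ means that $\eta=\kappa_cw$ satisfies
\[
 \eta(0)=\kappa_{c(0)}v,\qquad\eta'+[\delta c,\eta]=\zeta .
\]
For $c$ near $0$ this has a unique solution, which is a smooth tame function of $(c,v,\zeta)$. This follows from Lemma \ref{lem:duhamel} in the first case, and from integrating \eqref{eq:Ad} in the second. So Theorem \ref{thm:nm} applies.
\end{proof}

We write $\evol(\xi)$ for the endpoint of $\Psi^{-1}(0,\xi)$. In a tame Lie group, $\evol$ is thus smooth on a zero neighborhood of $C(I,\fg)$. Subdividing $I$ extends it to a smooth map on all of $C(I,\fg)$. Hence tame Lie groups are regular.

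\subsection{Lie's Third Theorem for tame Lie algebras}

\begin{theorem}\label{thm:lie3}
A tame Lie algebra $\fg$ is the Lie algebra of a tame local Lie group if and only if it is well-posed. In that case the local group can be chosen to have the Maurer--Cartan form \eqref{eq:kappa}.
\end{theorem}

\begin{proof}
Suppose that $\fg$ comes from a tame local Lie group. For small $\xi$ let $c=\Psi^{-1}(0,\xi)$. By \eqref{eq:Ad}, the unique solution of the adjoint equation is $u=\Ad(c)^{-1}v$. This is a tame function of $(\xi,v)$, so \eqref{eq:lin} gives \eqref{eq:wp}.

Conversely, let $\fg$ be well-posed and let $\kappa$ be the coframe of Proposition \ref{prop:coframe}. Denote by $\xi_y(t)=\kappa_{ty}y$ the logarithmic derivative of $t\mapsto ty$. For $x,y$ near $0$ put
\[
 x*y:=\Psi^{-1}(x,\xi_y)(1).
\]
This map is smooth tame, and $x*0=x$ and $0*y=y$.

We first show that $y\mapsto x*y$ preserves $\kappa$. Let $w$ be the derivative of $c=\Psi^{-1}(x,\xi_y)$ with respect to $y$ in the direction $v$. By \eqref{eq:variation} we have $\kappa_cw=L(\xi_y)^{-1}(0,d_v\xi_y)$, which does not depend on $x$. Comparing with $x=0$ at $t=1$ gives $\kappa_{x*y}w(1)=\kappa_yv$, as claimed. Consequently $\delta(x*c)=\delta c$ for all curves $c$ near $0$.

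The curves $t\mapsto(x*y)*(tz)$ and $t\mapsto x*(y*(tz))$ therefore have the same image $(x*y,\xi_z)$ under $\Psi$. For $x,y,z$ near $0$, both lie in the neighborhood on which $\Psi$ is injective. So they agree, and $*$ is associative near $0$.

Next, let $c$ be the curve with $c(0)=0$ and $\delta c(t)=-\xi_x(1-t)$, and put $x^{-1}:=c(1)$. This is a smooth tame function of $x$. The curves $x*c(t)$ and $(1-t)x$ have the same image under $\Psi$, so $x*x^{-1}=0$. Since all elements near $0$ have right inverses near $0$, associativity gives $x^{-1}*x=0$.

We have obtained a tame local Lie group. The form $\kappa$ is left invariant with $\kappa_0=\id$, so it is the Maurer--Cartan form of this group. By \eqref{eq:mc} its Lie bracket is the given one.
\end{proof}

The equivalence of categories stated in the introduction now follows from the usual argument for Lie's Second Theorem (cf.\ \cite{Mil84}).

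\begin{proposition}\label{prop:lie2}
Consider tame local Lie groups with Lie algebras $\fg,\fg'$ and Maurer--Cartan forms $\kappa,\kappa'$. Each continuous homomorphism $f\colon\fg\to\fg'$ is the differential of a unique germ $F$ of a smooth homomorphism. It is characterized by $F(0)=0$ and $F^*\kappa'=f\circ\kappa$, and it is smooth tame if $f$ is tame.
\end{proposition}

\begin{proof}
A homomorphism with differential $f$ satisfies the two conditions, and they force $F(y)=\evol(f\circ\xi_y)$. Define $F$ by this formula. As in the preceding proof,
\[
 \kappa'_{F(y)}dF(y)v=L(f\xi_y)^{-1}(0,fd_v\xi_y)(1)=f\big(L(\xi_y)^{-1}(0,d_v\xi_y)(1)\big)=f(\kappa_yv).
\]
So $F(x*(ty))$ and $F(x)*F(ty)$ have the same initial point and logarithmic derivative. Hence they agree.
\end{proof}

\begin{remark}
Let $G$ be a tame Lie group. By \eqref{eq:variation}, the map $x\mapsto\evol(\Lambda x)$ pulls the Maurer--Cartan form of $G$ back to \eqref{eq:kappa}. It is therefore the local isomorphism that integrates $\id_\fg$. Its value is the convergent product \eqref{eq:product}, which is thus a chart of every tame Lie group. For Banach--Lie groups and $S_\theta=\id$ it is the exponential chart.
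\end{remark}

On a Hilbert scale one can test well-posedness without solving any equation. Estimates of a similar type are used in \cite{GW85} to integrate representations.

\begin{corollary}\label{cor:energy}
Let $D\ge1$ be a self-adjoint operator on a real Hilbert space, and let $\fg=\bigcap_n\operatorname{dom}(D^n)$ be graded by the inner products $\langle x,y\rangle_n=\langle D^nx,D^ny\rangle$. Suppose that $\fg$ carries a tame Lie bracket such that, for some $r$ and all $n\ge r$,
\[
 |\langle[x,y],y\rangle_n|\lesssim\big(\|x\|_r\|y\|_n+\|x\|_{n+r}\|y\|_r\big)\|y\|_n .
\]
Then $\fg$ is the Lie algebra of a tame local Lie group.
\end{corollary}

\begin{proof}
The spectral projections $P_\theta$ of $D$ for $[1,\theta]$ are smoothing operators. Let $\|\xi\|_{2r}<1$ and $u'+[\xi,u]=\zeta$. Gronwall's inequality, applied first for $n=r$ and then for $n>r$, gives
\begin{equation}\label{eq:gronwall}
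 \|u(t)\|_n\lesssim\|u(0)\|_n+\|\zeta\|_n+\|\xi\|_{n+r}\big(\|u(0)\|_r+\|\zeta\|_r\big).
\end{equation}
For $\zeta=0$ this implies \eqref{eq:wp} with $2r$ in place of $r$.

For existence, solve $u_\theta'+P_\theta[\xi,u_\theta]=0$ with $u_\theta(0)=P_\theta v$ in the Hilbert space $P_\theta\fg$. Since $P_\theta$ is orthogonal for all the inner products, the same argument shows that the $u_\theta$ are bounded in $C(I,\fg)$. Hence $u_\theta'+[\xi,u_\theta]=(1-P_\theta)[\xi,u_\theta]$ tends to $0$ as $\theta\to\infty$. By \eqref{eq:gronwall} for differences, the $u_\theta$ converge to a solution. So $\fg$ is well-posed.
\end{proof}

\subsection{From local to global groups}

In this subsection we identify an identity neighborhood of a tame Lie group $G$ with a zero neighborhood in $\fg$. We need a product formula. Results of this type are known in greater generality \cite{Han20}, but here the proof is short.

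\begin{lemma}\label{lem:trotter}
Let $\xi\in C(I,\fg)$ be close to $0$. Let $N$ run through a sequence tending to infinity, and let $w_{N,i}\in\fg$, $0\le i<N$, satisfy $\max_i\|w_{N,i}-\xi(i/N)\|_n\to0$ for all $n$. Then the product in $G$ of the elements $w_{N,0}/N,\dots,w_{N,N-1}/N$ converges to $\evol(\xi)$. In particular, $\evol(\xi)$ is the limit of the products of the elements $\exp(\xi(i/N)/N)$.
\end{lemma}

\begin{proof}
Let $\beta(t)=3t^2-2t^3$. On $[i/N,(i+1)/N]$ let $\zeta_N$ be the logarithmic derivative of $t\mapsto\beta(Nt-i)w_{N,i}/N$. Then $\zeta_N$ is continuous and the product equals $\evol(\zeta_N)$. Uniformly in $t$ and $i$ we have $\zeta_N(t)-\beta'(Nt-i)\xi(i/N)\to0$. So the $\zeta_N$ are bounded, $\limsup\|\zeta_N\|_r\le\frac32\|\xi\|_r$, and $Z_N(t)=\int_0^t(\zeta_N-\xi)$ tends to $0$ in $C(I,\fg)$.

Put $\xi_s=\xi+s(\zeta_N-\xi)$ for $s\in I$. By \eqref{eq:variation}, the logarithmic derivative of $s\mapsto\evol(\xi_s)$ is
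\[
 L(\xi_s)^{-1}(0,Z_N')(1)=Z_N(1)-L(\xi_s)^{-1}(0,[\xi_s,Z_N])(1).
\]
By \eqref{eq:wp} and \eqref{eq:duhamel} this tends to $0$ uniformly in $s$. Hence $\evol(\xi)^{-1}\evol(\zeta_N)$ tends to the identity. For the last claim take $w_{N,i}=N\exp(\xi(i/N)/N)$.
\end{proof}

We use the following standard fact (\cite[III.1.9]{Bou98}, \cite[Appendix A]{WZ16}). If a local Lie group has an injective local homomorphism into an abstract group, then the image of a small connected identity neighborhood generates a connected Lie group with the given germ.

An \emph{integral subgroup} of $G$ with Lie algebra $\fh\subseteq\fg$ is a connected Lie group with an injective smooth homomorphism to $G$ whose differential is a topological isomorphism onto $\fh$. A subalgebra $\fh$ is \emph{stable} if $\Ad(\exp x)\fh=\fh$ for all $x\in\fh$.

\begin{theorem}\label{thm:sub}
Let $G$ be a tame Lie group and let $\fh\subseteq\fg$ be a closed subalgebra which is a tame space for the induced grading. Then $\fh$ is the Lie algebra of a regular integral subgroup if and only if it is stable. In that case the subgroup can be taken to be a tame Lie group.
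\end{theorem}

\begin{proof}
Stability is necessary, because a regular Lie group has an exponential function. Suppose that $\fh$ is stable. By Lemma \ref{lem:trotter}, $\Ad(\evol(\xi))^{\pm1}$ preserves $\fh$ for all small $\xi\in C(I,\fh)$. So for such $\xi$ and $v\in\fh$, the solution of the adjoint equation of $\fg$ stays in $\fh$. The estimate \eqref{eq:wp} is inherited from $\fg$. Thus $\fh$ is well-posed.

By Theorem \ref{thm:lie3} and Proposition \ref{prop:lie2}, $\fh$ has a tame local Lie group, and the inclusion integrates to a local homomorphism $F$ into $G$. It satisfies $v=(\kappa^{\fh}_x)^{-1}\kappa^{\fg}_{F(x)}dF(x)v$. By the continuity of the two coframes, Lemma \ref{lem:inj} applies, and $F$ is injective near $0$. Its image generates the required subgroup.
\end{proof}

\begin{corollary}\label{cor:global}
Let $\fh$ be a stable subalgebra as in Theorem \ref{thm:sub}, or a well-posed tame Lie algebra in which $\|x\|_0\lesssim\sum_{b\in B}\|[x,b]\|_n$ for some finite set $B\subseteq\fh$ and some $n$. Then $\fh$ is the Lie algebra of a tame Lie group. Every topologically split central extension of $\fh$ by a Mackey-complete space $\fz$ is the Lie algebra of an \'etale Lie $2$-group.
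\end{corollary}

\begin{proof}
In the second case, consider the local group with Maurer--Cartan form \eqref{eq:kappa}. The map $x\mapsto(\Ad(x)b)_{b\in B}$ has the differential $v\mapsto(\Ad(x)[\kappa_xv,b])_{b\in B}$, and $\|v\|_0\le2\|\kappa_xv\|_0$. By Lemma \ref{lem:inj}, the local homomorphism $\Ad$ into the abstract group $\Aut(\fh)$ is injective near $0$. So in both cases $\fh$ has a tame Lie group, which we may replace by its simply connected cover.

By \cite[Section 4]{WZ16}, if $\fh$ is the Lie algebra of a simply connected Lie group and $\omega$ is a continuous cocycle with values in a Mackey-complete space $\fz$, then $\fz\oplus_\omega\fh$ is the Lie algebra of an \'etale Lie $2$-group. This gives the last claim.
\end{proof}

\section{An application to transitive groups of diffeomorphisms}\label{sec:diff}

For $G=\Diff(M)$ we have $\fg=\cV(M)$, with the negative of the usual bracket, and a subalgebra is stable if and only if it is invariant under the flows of its elements. We first show that a transitive stable subalgebra supplies its own smoothing operators. The construction adapts G\aa rding's averaging \cite{Gar47}.

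\begin{lemma}\label{lem:garding}
Let $X_1,\dots,X_d\in\cV(M)$ span every tangent space, and put
\[
 \gamma(t)=\exp(t_1X_1)\circ\dots\circ\exp(t_dX_d)\qquad(t\in\R^d).
\]
There are compactly supported smooth functions $k_\theta$ on $\R^d$ such that
\[
 S_\theta v=\int_{\R^d}k_\theta(t)\,\gamma(t)^*v\,dt
\]
are smoothing operators on $\cV(M)$ and $\int k_\theta\to1$ as $\theta\to\infty$. These operators preserve every closed subspace that is invariant under the flows of the $X_i$.
\end{lemma}

\begin{proof}
By compactness there is an open ball $B$ around $0\in\R^d$ on which $t\mapsto\gamma(t)p$ is a submersion for each $p\in M$. Let $\chi\in C_c^\infty(B)$ equal $1$ near $0$. Let $\rho$ be a real Schwartz function whose Fourier transform equals $1$ near $0$, so that $\int\rho=1$ and all higher moments vanish. Put $k_\theta(t)=\chi(t)\theta^d\rho(\theta t)$. We verify \eqref{eq:smoothing} with $r=0$; the other claims are clear.

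The derivatives of order at most $n-m$ of $t\mapsto\chi(t)\gamma(t)^*v$ have $C^m$-norm $\lesssim\|v\|_n$. Taylor expansion at $t=0$ and the moment conditions give $\|S_\theta v-v\|_m\lesssim\theta^{m-n}\|v\|_n$.

For the other estimate, write $TM$ as a direct summand of a trivial bundle. The components of $S_\theta v$ are finite sums of expressions
\[
 Tf(p)=\int a(t,p)\,\theta^d\sigma(\theta t)\,f(\gamma(t)p)\,dt ,
\]
where $f$ is a component of $v$, $a\in C_c^\infty(B\times M)$, and $\sigma$ is a Schwartz function. Every such operator satisfies $\|Tf\|_m\lesssim\|f\|_m$ uniformly in $\theta$.

Let $Y\in\cV(M)$ act in the variable $p$. By the submersion property there are $b_i\in C^\infty(B\times M)$, independent of $f$, with $Y(f(\gamma(t)p))=\sum_ib_i(t,p)\,\partial_{t_i}(f(\gamma(t)p))$. Integration by parts in $t$ shows that $Y\circ T$ is a finite sum of operators of the same form, each multiplied by $1$ or $\theta$. Doing this $n-m$ times gives $\|Tf\|_n\lesssim\theta^{n-m}\|f\|_m$.
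\end{proof}

\begin{theorem}\label{thm:palais}
A closed transitive subalgebra $\fh\subseteq\cV(M)$ is the Lie algebra of a regular integral subgroup of $\Diff(M)$ if and only if it is stable.
\end{theorem}

\begin{proof}
Necessity is clear. By compactness, finitely many elements of $\fh$ span all tangent spaces. If $\fh$ is stable, it is therefore tame by Lemma \ref{lem:garding}, and Theorem \ref{thm:sub} applies.
\end{proof}

For a closed subgroup $H\subseteq\Diff(M)$ put $\fh=\{X\in\cV(M):\exp(\R X)\subseteq H\}$. We again identify an identity neighborhood with a zero neighborhood in $\cV(M)$.

\begin{lemma}\label{lem:tangent}
If $z_k\in H$ and $z_k/\eps_k\to w$ for positive numbers $\eps_k\to0$, then $w\in\fh$. The set $\fh$ is a closed stable subalgebra and is invariant under $\Ad(H)$.
\end{lemma}

\begin{proof}
For small $t>0$ and $N_k=\lfloor t/\eps_k\rfloor$ we have $N_kz_k\to tw$. By Lemma \ref{lem:trotter}, $z_k^{N_k}\to\exp(tw)$, so $w\in\fh$. Taking $z_k=\exp(X/k)\exp(Y/k)$ shows that $\fh$ is a linear subspace. It is closed and $\Ad(H)$-invariant by its definition. Differentiating $\Ad(\exp tX)Y$ shows that it is a subalgebra.
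\end{proof}

In finite dimensions, Cartan's theorem is proved by normalizing a sequence in $H$ that approaches the identity away from $\fh$ and taking a limit. Here the normalized sequence need not converge, since it may oscillate faster and faster. We will see that transitivity rules this out modulo $\fh$.

\begin{theorem}\label{thm:cartan}
Let $H\subseteq\Diff(M)$ be a closed subgroup whose Lie algebra $\fh$ is transitive. Then $\Diff(M)$ has a tame chart at the identity in which $H$ corresponds to $\fh$. In particular, $H$ is a submanifold and a regular tame Lie group in the induced topology.
\end{theorem}

\begin{proof}
Choose $X_1,\dots,X_d\in\fh$ spanning all tangent spaces, and equip $\fg=\cV(M)$ with the smoothing operators of Lemma \ref{lem:garding}. By Theorem \ref{thm:lie3} and Proposition \ref{prop:lie2}, $\Diff(M)$ has a tame chart in which the Maurer--Cartan form is \eqref{eq:kappa}. We work in this chart.

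\emph{Small elements of $\fh$ lie in $H$.} The map $\Lambda$ sends $\fh$ to $C(I,\fh)$. For small $\xi\in C(I,\fh)$ we have $\evol(\xi)\in H$ by Lemma \ref{lem:trotter}, and so the operators $A_\xi(t,s)$ preserve $\fh$. Hence
\begin{equation}\label{eq:preserve}
 \kappa_y\fh\subseteq\fh\qquad\text{for all }y\in\fh\text{ near }0 .
\end{equation}
For such $y$ the curve $\xi_y$ lies in $\fh$, and thus $y=\evol(\xi_y)\in H$.

\emph{Small elements of $H$ lie in $\fh$.} Suppose instead that $v_k\in H\setminus\fh$ and $v_k\to0$. Let $Q=\fg/\fh$, and write $|v|_n$ for the quotient seminorm of the class of $v$. The $S_\theta$ induce smoothing operators on $Q$. So $\eps_k:=|v_k|_0$ is positive, and $|v_k|_n/\eps_k^{3/4}\to0$ for all $n$ by \eqref{eq:interp}. Null sequences in a quotient of a Fr\'echet space lift to null sequences. We can therefore write
\[
 v_k=y_k+u_k\qquad\text{with }y_k\in\fh,\quad y_k\to0,\quad u_k=O(\eps_k^{3/4}).
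\]
For large $k$ the element $z_k:=y_k^{-1}*v_k$ lies in $H$. Taylor's formula gives
\[
 z_k=\kappa_{y_k}u_k+O(\eps_k^{3/2})=O(\eps_k^{3/4}).
\]
By \eqref{eq:preserve} and \eqref{eq:key} we have $|K_{y_k}u_k|_0\lesssim\|y_k\|_s\,\eps_k$. Therefore
\begin{equation}\label{eq:normone}
 |z_k|_0/\eps_k\to1 .
\end{equation}

Now we use that $H$ normalizes $\fh$. Since
\[
 \fh\ni\Ad(z_k)X_i=X_i+[z_k,X_i]+O(\eps_k^{3/2}),
\]
we have $[X_i,z_k]=O(\eps_k^{3/2})$ in $Q$. The flows of the $X_i$ act on $Q$, equicontinuously for bounded times, with generators $\ad X_i$. Integrating along one flow after another gives $\gamma(t)^*z_k-z_k=O(\eps_k^{3/2})$ in $Q$, uniformly for bounded $t$. Fix $\theta$ with $\int k_\theta\ne0$ and put $S=S_\theta/\int k_\theta$. Then
\[
 z_k=Sz_k+O(\eps_k^{3/2})\qquad\text{in }Q .
\]
For large $k$ choose $a_k\in z_k+\fh$ with $\|a_k\|_0\le2\eps_k$. By \eqref{eq:smoothing} the sequence $Sa_k/\eps_k$ is bounded in $\cV(M)$. By the Arzel\`a--Ascoli theorem, after passing to a subsequence it converges to some $w\in\cV(M)$. Then $z_k/\eps_k\to w$ in $Q$, and $|w|_0=1$ by \eqref{eq:normone}.

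Lifting a null sequence once more, we write $z_k=y_k'+\eps_kw_k$ with $y_k'\in\fh$ and $w_k\to w$ in $\fg$. Then $y_k'=O(\eps_k^{3/4})$, and so for large $k$
\[
 H\ni(y_k')^{-1}*z_k=\eps_kw_k+O(\eps_k^{3/2}).
\]
Lemma \ref{lem:tangent} gives $w\in\fh$, which contradicts $|w|_0=1$.

Thus $H$ and $\fh$ agree near $0$. Left translates of the chart make $H$ a submanifold. The group operations restrict to smooth tame maps on the tame space $\fh$, so $H$ is a tame Lie group, and hence regular.
\end{proof}

\begin{corollary}
The following subgroups of $\Diff(M)$ are regular tame Lie groups in the $C^\infty$-topology. In particular, they are locally contractible.
\begin{itemize}
\item[a)] The automorphism group of any family of tensor fields, subbundles of $TM$ and connections, provided that the infinitesimal automorphisms span every tangent space.
\item[b)] The closure of the group generated by the flows of any bracket-generating family of vector fields.
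\end{itemize}
\end{corollary}

\begin{proof}
These groups are closed. Their Lie algebras are transitive, in case b) because they are subalgebras by Lemma \ref{lem:tangent}.
\end{proof}

\begin{example}
Let $M=(\R/2\pi\Z)^2$ with coordinates $(x,y)$.
\begin{itemize}
\item[a)] The fields $a\partial_x+(b+f(x))\partial_y$, with $a,b\in\R$ and $f$ supported in $[0,1]$, form a closed transitive subalgebra that is not invariant under the flow of $\partial_x$. So stability in Theorem \ref{thm:palais} is not automatic.
\item[b)] The diffeomorphisms $(x,y)\mapsto(x,y+f(x))$, where $f=\sum_{k\ge1}a_k\cos(kx)$ is smooth and $a_k\in e^{-k}\Z$, form a closed subgroup that is totally disconnected but not discrete. So transitivity cannot be omitted from Theorem \ref{thm:cartan}.
\end{itemize}
\end{example}

\begin{remark}
Two questions remain open here. We do not know whether every closed stable subalgebra of $\cV(M)$ has a regular integral subgroup; Theorem \ref{thm:sub} covers the intransitive ones only if they admit smoothing operators. We also do not know whether a closed subgroup that acts transitively on the points of $M$ must have a transitive Lie algebra.
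\end{remark}

\appendix

\section{Appendix: The Nash--Moser theorem}

Hamilton proves the following theorem for his tame spaces \cite[III.1.1]{Ham82}. Since we only assume smoothing operators, we include a proof. It uses the classical smoothed Newton scheme (cf.\ \cite{LZ79,SR89}).

\begin{theorem}\label{thm:nm}
Let $f$ be a smooth tame map from a zero neighborhood in a tame space to a graded space, with $f(0)=0$. Suppose that every $df(x)$ is bijective and that $V(x)=df(x)^{-1}$ is a smooth tame family. Then $f$ restricts to a diffeomorphism between open zero neighborhoods whose inverse is smooth tame.
\end{theorem}

\begin{proof}
Choose $r\ge1$ and a ball $B=\{\|x\|_r<\delta\}$, $\delta\le1$, such that \eqref{eq:smoothing} holds, $df$ and $V$ satisfy \eqref{eq:lin} on $B$, and for $x,x+v\in B$
\[
 \|f(x)\|_n\lesssim\|x\|_{n+r},\qquad
 \|R(x,v)\|_n\lesssim\|v\|_{n+r}\|v\|_r+\|x\|_{n+r}\|v\|_r^2 .
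\]
Here $R(x,v)=f(x+v)-f(x)-df(x)v$.

\emph{Existence.} Put $a=6r+1$, $\mu=6a$, $N=12a$, $\theta_0=2$ and $\theta_{k+1}=\theta_k^{3/2}$. Given $y$ with $\|y\|_{r+N}\le1$, let $x_0=0$ and
\[
 e_k=y-f(x_k),\qquad v_k=V(x_k)e_k,\qquad x_{k+1}=x_k+S_{\theta_k}v_k .
\]
Assume inductively that $x_i\in B$ and $\|e_i\|_r\le\theta_i^{-\mu}$ for $i\le k$. The constants below do not depend on $k$.

For $n\ge2r$ we have $\|v_i\|_{n-2r}\lesssim\|x_i\|_n+\|y\|_n$, and hence
$\|x_{i+1}\|_n+\|y\|_n\lesssim\theta_i^{3r}(\|x_i\|_n+\|y\|_n)$.
Since $\prod_{i<k}\theta_i\le\theta_k^2$, and $C^k/\theta_k$ is bounded for each $C$, this gives
\begin{equation}\label{eq:nm1}
 \|x_k\|_n+\|v_k\|_{n-2r}\lesssim\theta_k^a\|y\|_n\qquad(n\ge2r).
\end{equation}
For $n\ge r$, estimating $\|v_k\|_{n-r}$ by \eqref{eq:lin} gives
\begin{equation}\label{eq:nm2}
 \|x_{k+1}-x_k\|_{n+r}\lesssim\theta_k^{3r}\big(\|e_k\|_n+\|x_k\|_n\|e_k\|_r\big).
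\end{equation}
If $x_{k+1}\in B$, then $e_{k+1}=df(x_k)(v_k-S_{\theta_k}v_k)-R(x_k,S_{\theta_k}v_k)$. By \eqref{eq:smoothing}, \eqref{eq:nm1} and \eqref{eq:nm2} we get, for $n\ge r$,
\[
 \|e_{k+1}\|_n\lesssim\theta_k^a\|e_k\|_r\|e_k\|_n+\big(\theta_k^{2a}\|e_k\|_r^2+\theta_k^{3a-N}\big)\|y\|_{n+N}.
\]
So $b_k=\theta_k^\mu\|e_k\|_n$ satisfies $b_{k+1}\lesssim\theta_k^{-1}b_k+\|y\|_{n+N}$. As $\theta_k\to\infty$, this and \eqref{eq:nm2} imply
\[
 \|e_k\|_n\lesssim\theta_k^{-\mu}\|y\|_{n+N},\qquad
 \|x_{k+1}-x_k\|_n\lesssim\theta_k^{-1}\|y\|_{n+N}.
\]
If $\|y\|_{r+N}$ is small enough, the case $n=r$ shows first that $x_{k+1}\in B$ and then that $\|e_{k+1}\|_r\le\theta_{k+1}^{-\mu}$. So the induction continues. The limit $g(y)=\lim x_k$ exists and satisfies $f(g(y))=y$ and $\|g(y)\|_n\lesssim\|y\|_{n+N}$ for $n\ge r$.

\emph{Injectivity.} For $w=f(x+v)-f(x)$ we have
\begin{equation}\label{eq:nm3}
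 v=V(x)\big(w-R(x,v)\big).
\end{equation}
If $\|x\|_{2r}\le1$, this and \eqref{eq:interp} give $\|v\|_0\lesssim\|w\|_r+\|v\|_0\|v\|_{12r}$. So $\|v\|_0\lesssim\|w\|_r$ when $x$ and $x+v$ lie in a small $\|\cdot\|_{12r}$-ball $B'$. Choose an open zero neighborhood $W$ with $g(W)\subseteq B'$. Then $f\colon B'\cap f^{-1}(W)\to W$ is bijective with inverse $g$.

\emph{Smoothness.} If $y_i\to y$ in $W$, then the $g(y_i)$ are bounded. By \eqref{eq:interp}, $g(y_i)-g(y)=O(\|y_i-y\|_r^{3/4})$, so $g$ is continuous. For $y_i=y+t_iw$, the remainder in \eqref{eq:nm3} is $O(|t_i|^{3/2})$. Hence $dg(y)w=V(g(y))w$, and it follows inductively that $g$ is smooth tame.
\end{proof}

\end{document}
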